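\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,natbib,enumitem,algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trans}{^{\mathsf T}}

\begin{document}

\begin{center}
{\Large\bf Polynomial-time Estimation and Classification for\\[4pt]
High-dimensional Gaussian Location Mixture Model}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Gaussian location mixture describes a population of $k$ latent classes that differ in their $d$-dimensional means and share a known covariance. Its density can be estimated from polynomially many observations. However, to our knowledge, all existing algorithms either restrict the means or take time superpolynomial in $k$. In this article, we give an estimator that attains Hellinger error $\eps$ with sample size and running time polynomial in $d$, $k$ and $1/\eps$, for arbitrary means and weights. The construction has three components. We use the Kronecker product structure of the class likelihood ratios, and cross-products of two artificial replicates of each subject, to learn small feature spaces one response at a time. We fit a density on these spaces by convex optimization. We then turn the fitted density into new centers for the feature spaces, in a way that prevents errors from accumulating. The same procedure clusters subjects in polynomial time at separation of order $\{\log(k/\eps)\}^{1/2}$. An extension estimates any mixture of $k$ product distributions on $\{1,\ldots,b\}^d$ in time $(db)^{O(\log(k/\eps))}$, where the best previous exponent for binary responses was of order $k^2$.
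\end{abstract}

\section{Introduction}
\label{sec:intro}

A finite mixture model represents a heterogeneous population as a collection of latent classes, each with a simple distribution of its own. In the Gaussian location mixture, the $d$ responses of a subject are normal given the class, with a class-specific mean and a common known covariance. After whitening, it is also called a mixture of spherical Gaussians. It is the basic probability model behind $k$-means clustering. In longitudinal studies, where the mean is a trajectory over time, it is the simplest form of a growth mixture model \citep{MS99}.

Our motivation is a gap between the statistical and the computational theory of this model. With $k$ classes, $\poly(d,k,1/\eps)$ observations suffice to estimate the density to total variation error $\eps$, but the classical procedures take time exponential in $k$ \citep{MV10,SOAJ14}. \citet{DK20} reduced the time to $\poly(dk/\eps)+(k/\eps)^{O(\log^2k)}$. \citet{DK25} obtained polynomial time when all the means lie in one ball of radius $O(\sqrt{\log k})$. Whether polynomial time is possible for arbitrary means has, to our knowledge, remained open. The answer is not obvious, because for Gaussian mixtures with unknown covariances there is strong evidence that it is negative \citep{DKS17,BRST21}.

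In this article, we answer the question affirmatively. One of our steps resembles a device of \citet{ZXL23} for multi-response growth curve models. There, a very large covariance is the sum of a Kronecker product and a nuisance term that only affects the diagonal blocks. Cross-products of distinct responses avoid the nuisance, and the Kronecker structure allows the small factors to be estimated one after another. We use cross-products of nonlinear features of the data, which raises three difficulties. First, the likelihood ratio of a class is a Kronecker product of $d$ univariate functions, and lies in a space of exponential dimension. We split each subject into two replicates whose errors are independent. Their cross-moment matrix has rank at most $k$, so the space can be compressed to dimension $k$ after each response is added. Second, the compression is accurate only for classes near a given center, and distant classes can make the features enormous. We truncate the features in a way that keeps the rank property for all classes and barely affects the nearby ones. Third, suitable centers are not available in advance. We show that a fitted density yields centers whose accuracy depends only on $k/\eps$, and not on the accuracy of the previous centers. We can therefore add the responses one at a time without any loss.

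Three lines of research are related to ours. The first concerns clustering of separated classes \citep{Das99,VW04}. A separation of order $\sqrt{\log k}$ is the threshold for recovering the means from polynomially many observations \citep{RV17}, and it is attained in quasi-polynomial time by \citet{HL18}, \citet{KSS18} and \citet{DKS18}. Polynomial time was obtained by \citet{LL22} at separation $(\log k)^{1/2+c}$ for any fixed $c>0$, and by \citet{DK25} at the optimal order when the largest and smallest distances between means are comparable. We need neither the extra exponent nor comparability. These last two papers introduced recursive projections of tensor powers of the means onto $k$-dimensional subspaces, and are the closest precedents for our Step 2. Our recursion runs over responses instead of tensor orders, and tolerates arbitrary distant classes. The second line concerns score-based estimation \citep{GKL25,CKS25}. In particular, \citet{GKL25} alternate between local polynomial fits and the renewal of warm starts by denoising, and obtain quasi-polynomial time. We owe this alternation to them, although both our fit and our analysis of the renewal are different. The third line concerns mixtures of binary product distributions, for which the running time was reduced from $(d/\eps)^{O(k^3)}$ \citep{FOS08} to $(d/\eps)^{O(k^2)}$, up to a factor depending on $k$ \citep{CM19}. We obtain the exponent $O(\log(k/\eps))$. We also use several standard tools, and credit them where they appear.

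We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm, $\otimes$ for the Kronecker product, and $x_{1:s}$ for the first $s$ entries of $x$. In any dimension, $\phi$ is the standard normal density and $\gamma$ is the corresponding measure. For a function $g$ and a vector of functions $F$, $\dist(g,F)$ is the $L^2$ distance from $g$ to the span of the entries of $F$. We call $F$ orthonormal if its entries are. The Hellinger distance is $H(f,g)=\|\sqrt f-\sqrt g\|_{L^2}$, and it bounds the total variation distance from above.

Section \ref{sec:method} describes the model and the procedures. Section \ref{sec:theory} states their guarantees and the extension to categorical responses. Section \ref{sec:discussion} discusses the limitations. All proofs are in the Supplementary Material that follows it.

\section{Model Estimation and Classification}
\label{sec:method}

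\subsection{High-dimensional Gaussian location mixture}

Each subject has an unobserved class $Z\in\{1,\ldots,k\}$ and an observed response vector
\begin{equation}\label{eq:model}
Y=\mu_Z+e\in\Rbb^d,\qquad \Pbb(Z=j)=\pi_j,\qquad e\sim\mathrm{Normal}(0,I_d),
\end{equation}
where $e$ is independent of $Z$. The means $\mu_j$ and the weights $\pi_j$ are unknown. For $s\le d$, let $p_{j,s}(x)=\phi(x-\mu_{j,1:s})$ and $p_s=\sum_j\pi_jp_{j,s}$, so that $p_s$ is the density of $Y_{1:s}$. Our goals are to estimate $p_d$, and to locate the class mean $\mu_Z$ of a new subject.

Given a target accuracy $\eps\in(0,1/2)$, we set
\begin{equation}\label{eq:tune1}
\begin{gathered}
w=\frac{\eps^2}{64k},\qquad \alpha=\frac{\eps}{8},\qquad \lambda=\frac{\eps^2}{64},\qquad \beta=\frac{\eps}{3d},\\
L=8\log(1/w)+75,\qquad m=\lceil 4w^{-1}\log(k/\beta)\rceil .
\end{gathered}
\end{equation}
Class $j$ is \emph{heavy} if $\pi_j\ge w$. A center $q\in\Rbb^s$ \emph{covers} class $j$ if $\|\mu_{j,1:s}-q\|^2\le L$. Note that $e^L$ is polynomial in $k/\eps$.

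\subsection{Density estimation}
\label{subsec:estimation}

The procedure has $d$ stages. Stage $s$ uses the first $s$ responses and a list $\Ccal_s$ of $m$ centers in $\Rbb^s$, which is meant to cover all heavy classes. The list $\Ccal_1$ consists of the first responses of $m$ subjects. Every use of data below draws new subjects and new auxiliary random variables. Each stage has five steps, and Steps 1 and 2 are carried out for every $q\in\Ccal_s$.

In Step 1, we create two replicates of a subject, in the manner of data fission \citep{LDWR25}. With independent standard normal vectors $\xi,\xi',\xi''\in\Rbb^s$, let
\begin{equation}\label{eq:replicates}
U=\frac{Y_{1:s}-q+\xi}{2}+\frac{\xi'}{\sqrt2},\qquad
U'=\frac{Y_{1:s}-q-\xi}{2}+\frac{\xi''}{\sqrt2}.
\end{equation}
Given $Z=j$, the vectors $U$ and $U'$ are jointly normal and uncorrelated. Hence they are independent $\mathrm{Normal}(\theta_j,I_s)$ vectors, with $\theta_j=(\mu_{j,1:s}-q)/2$.

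In Step 2, we build at most $k$ features, adding one response at a time. Set
\begin{equation}\label{eq:tune2}
\begin{gathered}
\zeta=\frac{\alpha}{3d},\qquad J=\lceil\log_2(e^{L/4}\zeta^{-2})\rceil,\qquad B=e^{L/2}\{k(J+1)\}^{1/2}\zeta^{-2},\\
\eta=\frac{w\zeta^2}{2},\qquad N_1=\Big\lceil\frac{dmB^4}{\beta\eta^2}\Big\rceil .
\end{gathered}
\end{equation}
Let $h=(h_0,\ldots,h_J)\trans$ be the Hermite polynomials, normalized in $L^2(\gamma)$, and let $F_0=1$. For $r=1,\ldots,s$, define functions of $u\in\Rbb^r$ by
\[
G_r(u)=F_{r-1}(u_{1:r-1})\otimes h(u_r),\qquad \bar G_r(u)=G_r(u)\,1\{\|G_r(u)\|\le B\}.
\]
The second moment of $\bar G_r(U_{1:r})$ contains the within-class covariance of the features, which is a nuisance of high rank. The cross-moment of the two replicates is free of it:
\begin{equation}\label{eq:cross}
M_r=\Ebb\{\bar G_r(U_{1:r})\bar G_r(U'_{1:r})\trans\}=\sum_{j=1}^k\pi_jg_{j,r}g_{j,r}\trans,
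\qquad g_{j,r}=\Ebb\{\bar G_r(U_{1:r})\mid Z=j\}.
\end{equation}
Let $\hat M_r$ be the symmetrized sample version of $M_r$ from $N_1$ subjects. Let the columns of $W_r$ be orthonormal eigenvectors for the $k$ largest eigenvalues of $\hat M_r$, or for all of them if there are fewer than $k$. We then set
\begin{equation}\label{eq:recursion}
F_r=W_r\trans G_r,\qquad r=1,\ldots,s,\qquad\text{and}\qquad v_q(x)=F_s(x-q)\,\phi(x-q)^{1/2}.
\end{equation}
By induction, $F_r$ is orthonormal in $L^2(\gamma)$, whatever the estimation errors. Thus $v_q$ is orthonormal for the Lebesgue measure.

In Step 3, we fit a density, using a positive semidefinite model \citep{MBR20}. Stack the blocks $v_q$, $q\in\Ccal_s$, into a vector $v$ of length $D$. Let $\Acal$ be the set of positive semidefinite matrices $A$ with unit trace that are block-diagonal, with one block $A_q$ for each center. For $A\in\Acal$, the function
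\[
f_A(x)=v(x)\trans Av(x)=\sum_{q\in\Ccal_s}v_q(x)\trans A_qv_q(x)
\]
is a probability density. Write $A^\lambda=(1-\lambda)A+\lambda I_D/D$, $\kappa=D/\lambda$, and $N_2=\lceil4\kappa^6\beta^{-2}\lambda^{-4}\rceil$. We maximize the likelihood by projected stochastic gradient steps \citep{NJLS09}. Starting from $A^{(1)}=I_D/D$, with one subject $Y^{(i)}$ for each step, let
\begin{equation}\label{eq:sgd}
A^{(i+1)}=\Pi_{\Acal}\Big\{A^{(i)}+\frac{2}{\kappa\sqrt{N_2}}\,\nabla_A\log f_{A^\lambda}(Y^{(i)}_{1:s})\big|_{A=A^{(i)}}\Big\}.
\end{equation}
The gradient is taken over block-diagonal symmetric matrices, and $\Pi_\Acal$ is the Frobenius projection onto $\Acal$. With $\bar A=N_2^{-1}\sum_{i\le N_2}A^{(i)}$ and $\hat A=\bar A^\lambda$, our estimate of $p_s$ is $\hat p_s=f_{\hat A}$.

In Step 4, we convert $\hat p_s$ into a denoiser, namely its F\"ollmer drift \citep{Fol85}. For $t\in[0,1)$ and $y\in\Rbb^s$, define
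\begin{equation}\label{eq:drift}
\Lambda(t,y)=\Ebb\big\{(\hat p_s/\phi)(y+\sqrt{1-t}\,\xi)\big\},\qquad \hat u_s(t,y)=\nabla_y\log\Lambda(t,y),
\end{equation}
where $\xi$ is standard normal. To each subject we attach the path $y(t)=tY_{1:s}+\omega(t)$, where $\omega$ is an independent standard Brownian bridge on $[0,1]$. The path is only ever simulated at finitely many times.

In Step 5, if $s<d$, we renew the centers. For each of $m$ subjects, we draw $t$ uniformly from $(0,1)$, and put the vector $(\hat u_s(t,y(t))\trans,Y_{s+1})\trans$ in $\Ccal_{s+1}$. Algorithm \ref{alg:main} summarizes the procedure.

\begin{algorithm}[t]
\caption{Density estimation procedure}
\label{alg:main}
Initialize $\Ccal_1$. For $s=1,\ldots,d$, run the following steps, and then return $\hat p_d$.
\begin{enumerate}[label=Step \arabic*.,leftmargin=*]
\item For each center $q\in\Ccal_s$, create replicates by \eqref{eq:replicates}.
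\item For each center, compute the features $v_q$ by \eqref{eq:cross} and \eqref{eq:recursion}.
\item Fit $\hat p_s$ by \eqref{eq:sgd}.
\item Form the denoiser $\hat u_s$ by \eqref{eq:drift}.
\item If $s<d$, denoise $m$ subjects and append their next responses to obtain $\Ccal_{s+1}$.
\end{enumerate}
\end{algorithm}

Two features of the construction deserve comment. First, we truncate each replicate separately, so \eqref{eq:cross} holds exactly. A distant class contributes one bounded rank-one term, and never has to be identified or removed.

Second, the integral in \eqref{eq:drift} has a closed form, again because of the Kronecker structure. Let $\Gamma(t,z)=\Ebb\{h(z+\sqrt{1-t}\,\xi)h(z+\sqrt{1-t}\,\xi)\trans\}$ for a scalar standard normal $\xi$. Its entries are polynomials in $(t,z)$. Completing the square gives
\begin{equation}\label{eq:closed}
\begin{gathered}
\Lambda(t,y)=\sum_{q\in\Ccal_s}\exp(q\trans y-t\|q\|^2/2)\,\tr(\hat A_qS_{q,s}),\\
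S_{q,0}=1,\qquad S_{q,r}=W_r\trans\{S_{q,r-1}\otimes\Gamma(t,y_r-tq_r)\}W_r,
\end{gathered}
\end{equation}
where the matrices $W_r$ are those of center $q$. This is the usual contraction of a tensor train \citep{Ose11}. Derivatives in $y_r$ follow by the product rule. The marginal densities of $\hat p_s$ follow from the same recursion, with $\Gamma$ replaced by $\phi(x_r-q_r)h(x_r-q_r)h(x_r-q_r)\trans$ for a retained response and by $I_{J+1}$ for an integrated one. Sampling from $\hat p_s$ thus reduces to $s$ draws from explicit univariate densities.

\subsection{Classification}
\label{subsec:class}

For a new subject $Y$, we draw one path $y(\cdot)$ and $n_0=\lceil8\log(4/\eps)\rceil$ independent uniform times $t_i$, and compute the points $\hat u_d(t_i,y(t_i))$. For each point, consider the smallest closed ball centered at it that contains more than half of the points. We let $\hat\mu(Y)$ be the point whose ball is smallest. Two subjects are assigned to the same class when their values of $\hat\mu$ are within the threshold given in Theorem \ref{thm:class}.

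\section{Theoretical Properties}
\label{sec:theory}

\subsection{Regularity conditions}

Our main results use the following two conditions.
\begin{enumerate}[label=(C\arabic*)]
\item The subjects are independent draws from model \eqref{eq:model}, and $k$ is known.
\item Arithmetic on real numbers, elementary functions, and uniform or normal random draws have unit cost. The eigendecomposition of a symmetric matrix has a cost polynomial in its size.
\end{enumerate}
Condition (C1) allows zero weights, so $k$ need only be an upper bound on the number of classes. It places no bound on the means, their separation, or the smallest weight. Any known nonsingular covariance reduces to (C1) by whitening. Condition (C2) specifies the real-number model in which we count operations.

\subsection{Estimation accuracy and running time}

We begin with the accuracy of the features, on which the other Gaussian results rest.

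\begin{theorem}\label{thm:features}
Suppose (C1) holds, and fix $s\le d$ and $q\in\Rbb^s$. With probability at least $1-\beta/m$, every heavy class $j$ covered by $q$ satisfies $\dist(\sqrt{p_{j,s}},v_q)\le\alpha$.
\end{theorem}

\noindent
The theorem makes no assumption on the classes that $q$ does not cover. It uses at most $k$ features, whereas the polynomials of degree $\log(k/\eps)$ in $d$ variables span a space of superpolynomial dimension. Our main result follows.

\begin{theorem}\label{thm:main}
Suppose (C1) and (C2) hold. There is a universal constant $C$ such that, for all $d,k\ge1$ and $\eps\in(0,1/2)$, Algorithm \ref{alg:main} uses at most $(dk/\eps)^C$ subjects and operations, and
\[
\Pbb\{H(\hat p_d,p_d)\le\eps\}\ge1-\eps .
\]
The density $\hat p_d$ and its marginal densities can be evaluated in at most $(dk/\eps)^C$ operations.
\end{theorem}

\noindent
The proof shows that $\hat p_s$ is at least a constant multiple of $w\,p_{j,s}$ on most of the mass of each heavy class, regardless of how well the other classes are fitted. This property alone makes the denoiser accurate, which is why the covering radius stays the same at all $d$ stages. The next theorem concerns classification.

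\begin{theorem}\label{thm:class}
Suppose (C1) and (C2) hold. There is a universal constant $C_0$ such that the following holds with $\rho=\{C_0\log(k/\eps)\}^{1/2}$. With probability at least $1-\eps$, Algorithm \ref{alg:main} produces a rule $\hat\mu$, computable in $\poly(d,k,1/\eps)$ operations, for which a new subject satisfies
\[
\Pbb\{\|\hat\mu(Y)-\mu_Z\|>\rho\mid\hat p_d\}\le\eps .
\]
If in addition $\min_{j\ne j'}\|\mu_j-\mu_{j'}\|>4\rho$, then on the same event the rule that groups two new subjects $Y,Y'$ when $\|\hat\mu(Y)-\hat\mu(Y')\|\le2\rho$ errs with conditional probability at most $2\eps$.
\end{theorem}

\noindent
When $\eps$ is a fixed negative power of $k$, the required separation has order $\sqrt{\log k}$. This order is necessary, since the Bayes rule confuses two equally weighted classes at distance $\Delta$ with probability $\Pbb\{\mathrm{Normal}(0,1)>\Delta/2\}$.

\subsection{Extension to categorical responses}
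\label{subsec:cat}

The alternation between fitting and denoising also applies to the latent class model, in which (C1) is replaced by the following condition.
\begin{enumerate}[label=(C\arabic*),start=3]
\item The subjects are independent draws from $p_d=\sum_{j=1}^k\pi_j\,P_{j,1}\otimes\cdots\otimes P_{j,d}$, where the $P_{j,r}$ are arbitrary unknown distributions on $\{1,\ldots,b\}$, $b\ge2$, and $k$ is known.
\end{enumerate}
Densities are now taken with respect to counting measure, and $p_{j,s}=P_{j,1}\otimes\cdots\otimes P_{j,s}$. A center is a tuple $q=(Q_1,\ldots,Q_s)$ of strictly positive distributions. It covers class $j$ if
\begin{equation}\label{eq:covercat}
\sum_{r=1}^s(1-a_{j,r})\le L,\qquad a_{j,r}=\sum_{x=1}^b\{P_{j,r}(x)Q_r(x)\}^{1/2}.
\end{equation}
The list $\Ccal_1$ consists of $m$ copies of the uniform distribution. In place of Steps 1 and 2, we complete each $\sqrt{Q_r}$ to an orthonormal basis of $\Rbb^b$. We let $v_q$ consist of all Kronecker products of $s$ such basis vectors in which at most $J'=\lceil\log_2(e^{2L}\alpha^{-2})\rceil$ factors differ from $\sqrt{Q_r}$. Step 3 is unchanged. In place of Steps 4 and 5, each of $m$ subjects gives a center with
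\begin{equation}\label{eq:catdenoise}
Q_r(\cdot)=\hat p_s(x_r=\cdot\mid x_{1:r-1}=Y_{1:r-1}),\qquad r=1,\ldots,s,
\end{equation}
and with $Q_{s+1}$ uniform.

\begin{theorem}\label{thm:cat}
Suppose (C2) and (C3) hold. There is a universal constant $C$ such that, for all $\eps\in(0,1/2)$, the modified algorithm uses at most $(db)^{C\log(k/\eps)}$ subjects and operations, and $\Pbb\{H(\hat p_d,p_d)\le\eps\}\ge1-\eps$. The density $\hat p_d$ can be evaluated and sampled within the same bound.
\end{theorem}

\noindent
The running time is quasi-polynomial in all parameters. For binary responses, the exponent of $d$ improves on that of \citet{CM19} whenever $\log(1/\eps)=o(k^2)$. Polynomial time is not to be expected here. The uniform distribution on strings with even parity on a hidden set of $1+\log_2k$ responses is a mixture of $k$ product distributions. For $k\le d$, learning such parities by statistical queries has complexity $d^{\Omega(\log k)}$ \citep{BFJKMR94}. Theorem \ref{thm:cat} matches this exponent when $1/\eps$ is at most polynomial in $k$.

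\section{Discussion}
\label{sec:discussion}

We have shown that the density of an arbitrary Gaussian location mixture can be estimated in polynomial time. Cross-products of replicates and the Kronecker structure reduce each neighborhood of the parameter space to $k$ features, and the fitted density locates the neighborhoods needed at the next stage.

Several questions remain. Like those of \citet{DK25} and \citet{GKL25}, our estimator is not itself a Gaussian mixture, and we do not know whether a $k$-component estimator can be found in polynomial time. The replicates in \eqref{eq:replicates} require the covariance to be known, so class-specific variances are not covered by Theorem \ref{thm:main}. Finally, the polynomial has a high degree and large constants. The result is about computational complexity, and we make no claim about numerical performance.

\appendix
\section*{Supplementary Material}
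\renewcommand{\thesubsection}{S\arabic{subsection}}
\setcounter{subsection}{0}

\subsection{Proof of Theorem \ref{thm:features}}

\emph{Step 1: the estimated eigenspaces.} Condition on $F_{r-1}$. The matrix $\hat M_r$ is an average of $N_1$ independent matrices with mean $M_r$ and Frobenius norm at most $B^2$. Hence $\Ebb\|\hat M_r-M_r\|_F^2\le B^4/N_1$. By Markov's inequality and a union bound, with probability at least $1-\beta/m$ we have $\|\hat M_r-M_r\|\le\eta$ for all $r\le s$. We work on this event.

Let $\Pi_r=W_rW_r\trans$. By \eqref{eq:cross}, $M_r$ is positive semidefinite with rank at most $k$. By Weyl's inequality, all discarded eigenvalues of $\hat M_r$ are at most $\eta$. Thus every unit vector $z$ in the range of $I-\Pi_r$ satisfies
\[
\pi_j(z\trans g_{j,r})^2\le z\trans M_rz\le z\trans\hat M_rz+\eta\le2\eta .
\]
For every heavy class it follows that
\begin{equation}\label{eq:s1}
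\|(I-\Pi_r)g_{j,r}\|\le(2\eta/w)^{1/2}=\zeta .
\end{equation}

\emph{Step 2: the Kronecker factors.} Fix a heavy class $j$ covered by $q$, and write $\theta=\theta_j$, so that $\|\theta\|^2\le L/4$. In the rest of the proof, norms and inner products of functions refer to $\gamma$. Define
\[
e_r(u_r)=\exp(\theta_ru_r-\theta_r^2),\qquad E_r(u)=e_1(u_1)\cdots e_r(u_r),\qquad E_0=1 .
\]
Direct calculation gives $\|e_r\|_{L^2}=\|E_r\|_{L^2}=1$, $\|E_r\|_{L^4}=\exp(\|\theta_{1:r}\|^2)\le e^{L/4}$, and
\[
p_{j,s}(x)^{1/2}=E_s(x-q)\,\phi(x-q)^{1/2}.
\]
It therefore suffices to show that $\delta_s\le\alpha$, where $\delta_r=\dist(E_r,F_r)$ and $\delta_0=0$.

The Hermite expansion of $e_r$ is $e^{-\theta_r^2/2}\sum_{l\ge0}\theta_r^lh_l/\sqrt{l!}$. Its squared coefficients are the probabilities of a Poisson variable $T$ with mean $\theta_r^2$. Hence
\[
\dist(e_r,h)^2=\Pbb(T>J)\le2^{-J}\Ebb(2^T)=2^{-J}e^{\theta_r^2}\le\zeta^2 .
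\]
The product of the projection of $E_{r-1}$ on the span of $F_{r-1}$ and the projection of $e_r$ on the span of $h$ lies in the span of $G_r$. Both projections have norm at most one, so
\begin{equation}\label{eq:s2}
\dist(E_r,G_r)\le\delta_{r-1}+\zeta .
\end{equation}

\emph{Step 3: the truncation.} Let $a=\int G_rE_r\,d\gamma$ be the coefficient vector of the projection of $E_r$ on the span of $G_r$. The density of $\mathrm{Normal}(\theta_{1:r},I_r)$ with respect to $\gamma$ is $cE_r$, where $c=\exp(\|\theta_{1:r}\|^2/2)\ge1$. Hence $g_{j,r}=c\int\bar G_rE_r\,d\gamma$. Let $\mathcal B=\{u:\|G_r(u)\|>B\}$. Since $G_r$ is orthonormal with at most $k(J+1)$ entries, Markov's inequality gives $\gamma(\mathcal B)\le k(J+1)/B^2=e^{-L}\zeta^4$. By Bessel's inequality and H\"older's inequality,
\[
\|a-g_{j,r}/c\|=\Big\|\int G_rE_r1_{\mathcal B}\,d\gamma\Big\|\le\|E_r1_{\mathcal B}\|_{L^2}\le\|E_r\|_{L^4}\,\gamma(\mathcal B)^{1/4}\le\zeta .
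\]
Together with \eqref{eq:s1}, this gives $\|(I-\Pi_r)a\|\le2\zeta$. The function $(\Pi_ra)\trans G_r$ lies in the span of $F_r$. By \eqref{eq:s2},
\[
\delta_r\le\dist(E_r,G_r)+\|(I-\Pi_r)a\|\le\delta_{r-1}+3\zeta .
\]
Therefore $\delta_s\le3d\zeta=\alpha$. \qed

\subsection{Three lemmas}

We drop the stage index $s$ in this section. Lemmas \ref{lem:fit} and \ref{lem:dom} hold for both Lebesgue and counting measure. They only use that each block $v_q$ is orthonormal and that $v\ne0$ almost everywhere. In the Gaussian case the latter holds because the entries of $F_s$ are nonzero polynomials. Lemma \ref{lem:fit} is an approximate form of the first-order condition for a mixture likelihood \citep{Lin83}.

\begin{lemma}\label{lem:fit}
Conditionally on $v$, with probability at least $1-\beta$,
\begin{equation}\label{eq:foc}
\int\frac{p\,f_A}{\hat p}\le1+4\lambda\qquad\text{for all }A\in\Acal .
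\end{equation}
\end{lemma}

\begin{proof}
For $A\in\Acal$ we have $\|v\|^2/\kappa\le f_{A^\lambda}\le\|v\|^2$. Hence $\ell(A)=-\int p\log(f_{A^\lambda}/\|v\|^2)$ is finite, continuous and convex on $\Acal$. Let $A^*$ be a minimizer. Let $V_i$ be the gradient in \eqref{eq:sgd}, which is the block-diagonal part of $(1-\lambda)vv\trans/f_{(A^{(i)})^\lambda}$ evaluated at the $i$th subject. Then $\|V_i\|_F\le\kappa$, and the conditional mean of $V_i$ given the past is $-\nabla\ell(A^{(i)})$.

Write $\sigma=2/(\kappa\sqrt{N_2})$. The projection is nonexpansive, and $\Acal$ has diameter at most 2. Expanding $\|A^{(i)}+\sigma V_i-A^*\|_F^2$ and summing over $i$ gives
\[
\sum_{i=1}^{N_2}\tr\{V_i(A^*-A^{(i)})\}\le\frac{2}{\sigma}+\frac{\sigma N_2\kappa^2}{2}=2\kappa\sqrt{N_2}.
\]
By convexity, $\Ebb\,\ell(\bar A)-\ell(A^*)\le2\kappa/\sqrt{N_2}\le\beta\lambda^2/\kappa^2$. Thus, with probability at least $1-\beta$, we have $\ell(\bar A)-\ell(A^*)\le\lambda^2/\kappa^2$.

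On this event, fix $A\in\Acal$. Put $R=f_{A^\lambda}/\hat p\in[0,\kappa]$ and $\tau=\lambda/\kappa^2\le1/2$. Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$,
\[
\frac{\lambda^2}{\kappa^2}\ge\ell(\bar A)-\ell\{(1-\tau)\bar A+\tau A\}=\int p\log\{1+\tau(R-1)\}\ge\tau\int p\,(R-1)-\tau^2\kappa^2 .
\]
Hence $\int pR\le1+2\lambda$. Finally, $f_{A^\lambda}\ge(1-\lambda)f_A$, and $(1+2\lambda)/(1-\lambda)\le1+4\lambda$ because $\lambda\le1/4$.
\end{proof}

\begin{lemma}\label{lem:dom}
Suppose \eqref{eq:foc} holds, and every heavy class $j$ has $\dist(\sqrt{p_j},v_q)\le\alpha$ for some center $q$ in the list. Then:
\begin{enumerate}[label=(\roman*)]
\item for every heavy $j$ and $\tau\in(0,1)$, if $X$ has density $p_j$, then
$\Pbb\{\hat p(X)<\tau w\,p_j(X)/8\}\le\tau+8\alpha^2$;
\item $H(\hat p,p)\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a heavy class $j$, project $\sqrt{p_j}$ on the span of $v_q$ and normalize the result to unit norm. Call its square $f_j$. Then $f_j=f_A$ for a rank-one $A\in\Acal$, and
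\[
H^2(f_j,p_j)\le2-2(1-\alpha^2)^{1/2}\le2\alpha^2 .
\]

(i) Where $f_j<p_j/4$, we have $(\sqrt{p_j}-\sqrt{f_j})^2>p_j/4$. Hence $\Pbb\{f_j(X)<p_j(X)/4\}\le8\alpha^2$. Since $p\ge wp_j$, \eqref{eq:foc} gives $\Ebb\{f_j(X)/\hat p(X)\}\le2/w$. By Markov's inequality, $\Pbb\{\hat p(X)<\tau wf_j(X)/2\}\le\tau$. Combining the two bounds proves (i).

(ii) For the classes that are not heavy, let $f_j=f_{I_D/D}$. Then $f=\sum_j\pi_jf_j$ equals $f_A$ for some $A\in\Acal$. By joint convexity of $H^2$,
\[
H^2(p,f)\le2\alpha^2+2kw=\eps^2/16 .
\]
Let $g=(pf)^{1/2}$, so that $\int g=1-H^2(p,f)/2$. By \eqref{eq:foc},
\[
\int(\sqrt g-\sqrt{\hat p})^2\le\int\frac{(g-\hat p)^2}{\hat p}=\int\frac{pf}{\hat p}-2\int g+1\le4\lambda+H^2(p,f)\le\frac{\eps^2}{8}.
\]
At every point, $\sqrt g$ lies between $\sqrt p$ and $\sqrt f$. Hence $\|\sqrt g-\sqrt p\|_{L^2}\le H(p,f)\le\eps/4$. The triangle inequality gives $H(\hat p,p)\le\eps/\sqrt8+\eps/4\le\eps$.
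\end{proof}

The last lemma is a tail version of the identity between relative entropy and mismatched estimation error \citep{Ver10}. Its proof uses the classical Hellinger process \citep{JS03}.

\begin{lemma}\label{lem:denoise}
Let $X\sim\mathrm{Normal}(\mu,I_s)$, and let $y(t)=tX+\omega(t)$ for an independent standard Brownian bridge $\omega$. Suppose $\Pbb\{\hat p(X)<e^{-K}\phi(X-\mu)\}\le\tau$. Then, with probability at least $1-2\tau$,
\[
\int_0^1\|\hat u(t,y(t))-\mu\|^2\,dt\le4K+8\log(1/\tau).
\]
\end{lemma}

\begin{proof}
The process $\mathsf B_t=y(t)-t\mu$ is a standard Brownian motion, and $y(1)=X$. By \eqref{eq:closed}, $\Lambda$ extends smoothly to $[0,1]\times\Rbb^s$, with $\Lambda(1,\cdot)=\hat p/\phi$. It is positive for $t<1$, it satisfies $\partial_t\Lambda+\Delta_y\Lambda/2=0$, and $\Lambda(0,0)=\int\hat p=1$. Define
\[
R_t=\Lambda(t,y(t))\exp\{-\mu\trans y(t)+t\|\mu\|^2/2\},\qquad
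z_t=\hat u(t,y(t))-\mu,\qquad I_t=\int_0^t\|z_{t'}\|^2dt' .
\]
Then $R_0=1$ and $R_1=\hat p(X)/\phi(X-\mu)$. For $t<1$, It\^o's formula gives
\[
d\log\Lambda(t,y(t))=\hat u\trans dy(t)-\|\hat u\|^2dt/2,
\qquad\text{and so}\qquad
\log R_t=\int_0^tz_{t'}\trans d\mathsf B_{t'}-I_t/2 .
\]
It follows that $R_t^{1/2}e^{I_t/8}=\exp(\frac12\int_0^tz_{t'}\trans d\mathsf B_{t'}-I_t/8)$ is a positive local martingale on $[0,1)$ that starts at one. Its expectation is at most one. Since $R_1>0$ almost surely, Fatou's lemma gives $\Ebb(R_1^{1/2}e^{I_1/8})\le1$. With probability at least $1-2\tau$, both $R_1^{1/2}e^{I_1/8}\le1/\tau$ and $R_1\ge e^{-K}$ hold. These two inequalities imply the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: covering.} We show by induction that each $\Ccal_s$ covers every heavy class, outside an event of small probability. A subject from class $j$ has $|Y_1-\mu_{j,1}|\le1$ with probability more than $2/3$. Hence $\Ccal_1$ misses some heavy class with probability at most $k(1-w/4)^m\le\beta$.

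Suppose $\Ccal_s$ covers every heavy class, and condition on it. By Theorem \ref{thm:features}, a union bound over the $m$ centers, and Lemma \ref{lem:fit}, the hypotheses of Lemma \ref{lem:dom} hold at stage $s$ with probability at least $1-2\beta$. Condition on such an outcome, suppose $s<d$, and fix a heavy class $j$.

Apply Lemma \ref{lem:dom}(i) with $\tau=1/16$. Since $8\alpha^2\le1/32$, a subject from class $j$ satisfies
\begin{equation}\label{eq:domstage}
\Pbb\{\hat p_s(Y_{1:s})<(w/128)\,p_{j,s}(Y_{1:s})\}\le1/8 .
\end{equation}
Apply Lemma \ref{lem:denoise} with $\tau=1/8$ and $K=\log(128/w)$, and then Markov's inequality to the uniform time $t$. With probability at least $(3/4)(1/2)$,
\[
\|\hat u_s(t,y(t))-\mu_{j,1:s}\|^2\le8\log(128/w)+16\log8\le L-1 .
\]
Independently, $|Y_{s+1}-\mu_{j,s+1}|\le1$ with probability more than $2/3$. Thus a subject from class $j$ yields a center covering class $j$ with probability at least $1/4$. Each new center therefore covers class $j$ with probability at least $w/4$, and $\Ccal_{s+1}$ misses some heavy class with probability at most $k(1-w/4)^m\le\beta$.

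\emph{Step 2: accuracy.} Summing the failure probabilities over the stages, the hypotheses of Lemma \ref{lem:dom} hold at stage $d$ with probability at least $1-3d\beta=1-\eps$. On this event, Lemma \ref{lem:dom}(ii) gives $H(\hat p_d,p_d)\le\eps$.

\emph{Step 3: cost.} We have $e^L=e^{75}w^{-8}$ and $D\le mk$. By \eqref{eq:tune1} and \eqref{eq:tune2}, the quantities $m$, $J$, $B$, $N_1$, $D$ and $N_2$ are all bounded by a fixed power of $dk/\eps$. Each stage uses at most $mdN_1+N_2+m$ subjects. The features are evaluated through \eqref{eq:recursion}, with matrices of size at most $k(J+1)$. The projection $\Pi_\Acal$ is computed by diagonalizing the blocks and projecting the eigenvalues onto the simplex. The denoiser and the marginal densities are evaluated through \eqref{eq:closed}. Each of these operations has polynomial cost. \qed

\subsection{Proof of Theorem \ref{thm:class}}

We work on the event in Step 2 of the preceding proof. The new subject belongs to a class that is not heavy with probability at most $kw\le\eps/4$. Suppose it belongs to a heavy class $j$. By Lemma \ref{lem:dom}(i) with $\tau=\eps/8$, the hypothesis of Lemma \ref{lem:denoise} holds with $K=\log\{64/(\eps w)\}$ and $\tau=\eps/4$. Hence, with probability at least $1-\eps/2$,
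\[
\int_0^1\|\hat u_d(t,y(t))-\mu_j\|^2dt\le I_0,\qquad I_0=4K+8\log(4/\eps).
\]
Given such a path, each of the $n_0$ points lies within $2\sqrt{I_0}$ of $\mu_j$ with probability at least $3/4$, independently of the others. Call such points good. By Hoeffding's inequality, more than half of the points are good, except with probability at most $e^{-n_0/8}\le\eps/4$. In that case the ball of any good point has radius at most $4\sqrt{I_0}$. The selected ball is no larger, and it contains a good point. Therefore $\|\hat\mu(Y)-\mu_j\|\le6\sqrt{I_0}$. Since $36I_0\le C_0\log(k/\eps)$ for a universal $C_0$, the first claim follows. For the second, suppose both subjects are located to within $\rho$. Their estimates are then within $2\rho$ of each other if they share a class, and more than $2\rho$ apart otherwise. \qed

\subsection{Proof of Theorem \ref{thm:cat}}

We replace Theorem \ref{thm:features} and Lemma \ref{lem:denoise} by categorical counterparts, and then repeat the induction.

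\emph{Step 1: features.} Suppose $q$ covers class $j$. The unit vector $\sqrt{P_{j,r}}$ has coefficient $a_{j,r}$ on $\sqrt{Q_r}$, and squared norm $1-a_{j,r}^2$ on the remaining basis vectors. Expanding the Kronecker product $\sqrt{p_{j,s}}$ shows that $\dist(\sqrt{p_{j,s}},v_q)^2=\Pbb(T>J')$, where $T$ is a sum of independent Bernoulli variables with means $1-a_{j,r}^2$. By \eqref{eq:covercat}, $\Ebb(T)\le2L$. Hence
\[
\dist(\sqrt{p_{j,s}},v_q)^2\le2^{-J'}\Ebb(2^T)\le2^{-J'}e^{2L}\le\alpha^2 .
\]
The block $v_q$ is orthonormal, has at most $(db)^{J'}$ entries, and contains the strictly positive function $\otimes_r\sqrt{Q_r}$. Thus Lemmas \ref{lem:fit} and \ref{lem:dom} apply, and $\hat p_s>0$ everywhere. In particular, the new centers \eqref{eq:catdenoise} are strictly positive.

\emph{Step 2: renewal.} Suppose the hypotheses of Lemma \ref{lem:dom} hold at stage $s$. Let $Y$ come from a heavy class $j$, and define $Q_r$ by \eqref{eq:catdenoise}. Both $Q_r$ and $a_{j,r}>0$ are determined by $Y_{1:r-1}$. Given $Y_{1:r-1}$, the variable $\{Q_r(Y_r)/P_{j,r}(Y_r)\}^{1/2}$ has mean $a_{j,r}$. Since $\prod_{r\le s}Q_r(Y_r)=\hat p_s(Y_{1:s})$, we obtain
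\[
\Ebb\Big[\Big\{\frac{\hat p_s(Y_{1:s})}{p_{j,s}(Y_{1:s})}\Big\}^{1/2}\prod_{r=1}^sa_{j,r}^{-1}\Big]=1 .
\]
Inequality \eqref{eq:domstage} holds as before. Together with Markov's inequality, it shows that, with probability at least $3/4$,
\[
\sum_{r=1}^s(1-a_{j,r})\le-\sum_{r=1}^s\log a_{j,r}\le\frac12\log(128/w)+\log8\le L-1 .
\]
The appended uniform distribution adds at most one to this sum. Hence each new center covers class $j$ with probability at least $w/4$.

\emph{Step 3: conclusion.} The list $\Ccal_1$ covers every class because $L\ge1$. The induction in the proof of Theorem \ref{thm:main} now gives $H(\hat p_d,p_d)\le\eps$ with probability at least $1-\eps$. The density $\hat p_s$ is a linear combination of at most $D^2$ functions, each of which is a product over the responses. Its marginal and conditional probabilities are therefore computable in $\poly(D,d,b)$ operations, which also gives a sampler. The total cost is polynomial in $D$, $d$, $b$ and $k/\eps$. Since $D\le m(db)^{J'}$, $J'=O(\log(k/\eps))$ and $k/\eps\le(db)^{\log_2(k/\eps)}$, it is at most $(db)^{C\log(k/\eps)}$. \qed

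\end{document}
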